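\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Ribbon categories with positive twist come from quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated semisimple ribbon category of moderate growth with positive twist is the representation category of a quantized connected reductive group. Nothing is assumed about the fusion rules, and no unitary structure, fiber functor or classical limit is required. As an application, we identify the link invariants of lattice models with positive twist, of both vertex and face type.
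\end{abstract}

\maketitle

\section{Introduction}

Hayashi \cite{Ha} showed that every closable solution of the Yang--Baxter equation, of vertex or face type, generates a ribbon category. This raises the question of which ribbon categories arise, and in particular of when they must come from Drinfeld--Jimbo quantum groups. All of them have \emph{moderate growth}: the length of $A^{\otimes n}$ grows at most exponentially in $n$. For symmetric tensor categories, Deligne \cite{De} proved that this condition alone produces a supergroup.

For braided categories, the known recognition theorems need Lie-theoretic input. Drinfeld \cite{Dr} starts from a formal deformation of an enveloping algebra. Kazhdan--Wenzl \cite{KW}, Tuba--Wenzl \cite{TW} and Martirosyan--Wenzl \cite{MW} start from the fusion rules of a group of type $A$, $BCD$ and $G_2$ respectively. Rosso \cite{Ro} and Andruskiewitsch--Schneider \cite{AS} start from a pointed Hopf algebra, so that the torus is given. In the classification of braidings and ribbon structures in \cite{Ha}, the group is also fixed in advance.

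The purpose of this paper is to prove a recognition theorem with no such input. We say that a semisimple ribbon category $\CC$ over $\C$ has \emph{positive twist} if there is a homomorphism $v\colon\C^\times\to\Q$ such that
\[
 v(\theta_X)>0\quad\text{for every simple object }X\not\cong\one .
\]
For example, this holds if these twists are, up to roots of unity, positive rational powers of one number $q$ which is not a root of unity. We show that \emph{a finitely generated semisimple ribbon category of moderate growth with positive twist is braided equivalent to the representation category of a multiparameter quantization of a connected reductive group} (Theorem \ref{main}). Thus the weight lattice, the root system and Weyl's fusion rules all follow from the axioms. For lattice models with positive twist, semisimple or not, the link invariant is therefore that of a quantum group (Theorem \ref{lattice}).

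Neither hypothesis can be omitted. The twists of a ribbon fusion category are roots of unity \cite{Va,Et}, while the generic HOMFLY category has positive twist but not moderate growth. We do not treat the case where $v(\theta_X)$ takes both signs.

The proof starts from Vafa's determinant identity \cite{Va}. We read it as saying that $X\mapsto v(\theta_X)X$ is a second order differential operator on the Grothendieck ring. Far from the unit, the fusion graph turns out to be graded by a lattice on which this operator is a flat Laplacian. This yields highest weights, by an argument which reverses Freudenthal's proof \cite{Fr} of the Weyl character formula. We then construct a fiber functor by a limit modelled on that of Kazhdan--Lusztig \cite{KL} (cf.\ \cite{NT}), and extract the Chevalley generators from the braiding as in \cite{RTF}.

Section 2 recalls quantized reductive groups. Section 3 studies the twist as an operator on the Grothendieck ring, and Section 4 studies the fusion graph at infinity. In Section 5 we construct highest weights, and in Section 6 we prove the classification theorem. Section 7 applies it to lattice models.

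\medskip
\noindent{\it Notation.}
Tensor categories are $\C$-linear, rigid and strict, with finite-dimensional morphism spaces and $\End(\one)=\C$. The braiding is $c$, and the twist satisfies $\theta_{A\otimes B}=(\theta_A\otimes\theta_B)c_{B,A}c_{A,B}$. A semisimple tensor category is \emph{finitely generated} if every simple object occurs in a tensor power of one object $V$. An \emph{order} on a lattice $\Lambda$ means the total order induced by an injective homomorphism $\Lambda\to\R$. We identify a function on a set $M$ with a diagonal operator on $\C M$.

\section{Quantized reductive groups}

Let $\Lambda$ be a lattice and $f\colon\Lambda\times\Lambda\to\C^\times$ a bicharacter. For $\beta\in\Lambda$, let $K_\beta$ and $L_\beta$ act on vectors of weight $\mu$ by $f(\mu,\beta)$ and $f(\beta,\mu)^{-1}$ respectively. Given $\alpha_i\in\Lambda$ $(i\in I)$, we consider operators $E_i,F_i$ of degrees $\alpha_i,-\alpha_i$ on finite-dimensional $\Lambda$-graded spaces such that
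\begin{equation}\label{EF}
 [E_i,F_j]=\delta_{ij}(K_{\alpha_i}-L_{\alpha_i}).
\end{equation}
They act on tensor products by
\begin{equation}\label{cop}
 \Delta(E_i)=E_i\otimes K_{\alpha_i}+1\otimes E_i,\qquad
 \Delta(F_i)=F_i\otimes1+L_{\alpha_i}\otimes F_i .
\end{equation}
Suppose that $\Lambda$ is the weight lattice of a connected reductive group $G$ with simple roots $\alpha_i$. We call $f$ \emph{admissible} if no $q_i:=f(\alpha_i,\alpha_i)$ is a root of unity and
\begin{equation}\label{adm}
 f(\alpha_i,\mu)f(\mu,\alpha_i)=q_i^{\alpha_i^\vee(\mu)}\qquad(\mu\in\Lambda).
\end{equation}
In this case we denote by $\CC(G,f)$ the tensor category of the graded spaces above.

Multiplying $E_i$ and $F_i$ by suitable functions of the weight turns \eqref{EF} into the Drinfeld--Jimbo relations, with one parameter for each simple factor of $G$. The Serre relations hold automatically on finite-dimensional modules. We use the following standard facts (see \cite{Lu,Ja}, and \cite{ARS,PHR} for the multiparameter form).

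\begin{prop}\label{std}
The category $\CC(G,f)$ is semisimple. Its simple objects $L(\lambda)$ are indexed by the dominant weights and have the Weyl characters. It is a ribbon category, whose braiding is the flip composed with
\begin{equation}\label{R}
 R=\mathsf f\,\Theta,\qquad\Theta=1+\sum_{\beta\ne0}\Theta_\beta .
\end{equation}
Here $\mathsf f$ acts in biweight $(\mu,\nu)$ by $f(\mu,\nu)$. The term $\Theta_\beta$ has bidegree $(\beta,-\beta)$ and is a polynomial in the $E_i\otimes1$ and $1\otimes F_i$.
\end{prop}

\begin{lem}\label{roots}
Let $f$ be a bicharacter on an ordered lattice $\Lambda$ such that $(\mu,\nu):=\frac12v(f(\mu,\nu)f(\nu,\mu))$ is positive definite, and let $\alpha_i>0$ $(i\in I)$. Suppose that \eqref{EF} holds on a finite-dimensional graded space $W$ whose weights generate $\Lambda$. Then the $\alpha_i$ are the simple roots of a root datum on $\Lambda$ for which $f$ is admissible. In particular, $\#I\le\operatorname{rank}\Lambda$.
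\end{lem}

\begin{proof}
Since $v(q_i)>0$, $q_i$ is not a root of unity. If $w\ne0$ has weight $\mu$ and $E_iw=0$, then
\[
 E_iF_i^nw=(1+q_i+\dots+q_i^{n-1})\bigl(q_i^{1-n}f(\mu,\alpha_i)-f(\alpha_i,\mu)^{-1}\bigr)F_i^{n-1}w .
\]
Hence $f(\alpha_i,\mu)f(\mu,\alpha_i)$ is a nonnegative power of $q_i$. Similarly it is a nonpositive power if $F_iw=0$. Every weight of $W$ is congruent modulo $\alpha_i$ to such a weight. So \eqref{adm} defines an integral linear form $\alpha_i^\vee$, and $\alpha_i^\vee(\mu)=2(\mu,\alpha_i)/(\alpha_i,\alpha_i)$.

By \eqref{EF}, $E_j\ne0$. For $i\ne j$, the element $E_jK_{\alpha_j}^{-1}\in\End(W)$ is killed by the adjoint action of $F_i$. Hence $\alpha_i^\vee(\alpha_j)\le0$. Vectors in an open half-space with mutually nonpositive inner products are linearly independent. Thus $(\alpha_i^\vee(\alpha_j))$ is a Cartan matrix of finite type.
\end{proof}

\section{Twists and the Grothendieck ring}

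In Sections 3--6, $\CC$ is a finitely generated semisimple ribbon category of moderate growth. Let $\KK$ be its complexified Grothendieck ring, with the set $\Irr$ of simple objects as an orthonormal basis. It is commutative. Duality extends to an antilinear involution $a\mapsto a^*$, and multiplication by $a^*$ is adjoint to multiplication by $a$. We write $\tau(a)$ for the coefficient of $\one$ in $a$.

We choose the generator $V$ to be the tensor square of a self-dual object containing $\one$. Then $V$ is a positive operator and is the adjacency matrix of a connected graph on $\Irr$. For each vertex $x$,
\begin{equation}\label{norm}
 \|V\|=\lim_{n\to\infty}\|V^nx\|^{1/n}.
\end{equation}
Indeed, $\|Vu\|^n\le\|V^nu\|$ for a finitely supported unit vector $u$, and $|u|$ is dominated by a multiple of some $V^kx$. By moderate growth, the limit is finite. Hence $\KK$ acts on $\ell^2(\Irr)$ by bounded normal operators, and the graph has bounded valency.

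Fix a homomorphism $v\colon\C^\times\to\Q$ and let $h$ be the function $h_X=v(\theta_X)$ on $\Irr$. We have $h_\one=0$ and $h_{X^*}=h_X$. Regarding $h$ as an operator on $\KK$, we set
\[
 \Gamma(a,b)=h(ab)-h(a)b-a\,h(b)\qquad(a,b\in\KK).
\]
Since $\tau\circ h=0$ and $\tau(a\,h(b))=\tau(h(a)b)$, we have
\begin{equation}\label{parts}
 \tau(\Gamma(a,b))=-2\tau(a\,h(b)).
\end{equation}

\begin{lem}[cf.\ \cite{Va,Et}]\label{vafa}
The map $\Gamma$ is a derivation in each variable. Equivalently, $[[h,a],b]$ is multiplication by $\Gamma(a,b)$.
\end{lem}

\begin{proof}
For objects $A,B$, put $m_{A,B}=c_{B,A}c_{A,B}$. The coefficient of $Z\in\Irr$ in $\Gamma(A,B)$ is the value of $v$ on the determinant of $m_{A,B}$ acting on $\Hom(Z,A\otimes B)$. By the hexagon axiom, $m_{A\otimes B,C}$ is the product of $1\otimes m_{B,C}$ and a conjugate of $m_{A,C}\otimes1$. Taking determinants gives $\Gamma(AB,C)=A\,\Gamma(B,C)+\Gamma(A,C)B$.
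\end{proof}

\begin{lem}\label{sign}
Suppose that $h$ is bounded below. Then $\Gamma(b,b)\le0$ on $\ell^2(\Irr)$ for every $b=b^*\in\KK$. Moreover $h\ge0$, and the simple objects with $h_X=0$ span a tensor subcategory.
\end{lem}

\begin{proof}
Let $h'=h+\mathrm{const}\ge0$. For a real polynomial $p$, Lemma \ref{vafa} gives
\[
 p'(b)^2\Gamma(b,b)=p(b)^2h'+h'p(b)^2-2p(b)h'p(b).
\]
Hence $\langle p'(b)^2\Gamma(b,b)a,a\rangle\le2\operatorname{Re}\langle p(b)^2a,h'a\rangle$ for $a\in\KK$. This inequality extends to $C^1$ functions $p$. Adding the cases $p(t)=\cos st$ and $p(t)=\sin st$, we get $s^2\langle\Gamma(b,b)a,a\rangle\le2\langle a,h'a\rangle$. Letting $s\to\infty$ proves the first assertion.

Write $X=b_1+ib_2$ with $b_k=b_k^*$. By \eqref{parts}, $-2h_X=\sum_k\tau(\Gamma(b_k,b_k))\le0$. If $h_X=0$, then $\Gamma(b_k,b_k)=0$, and $\Gamma(X,\cdot)=0$ by semidefiniteness. So $h_X=h_Y=0$ implies $h(XY)=0$.
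\end{proof}

From now until Theorem \ref{main}, we assume that $h_X>0$ for all $X\ne\one$.

\begin{lem}\label{domain}
The only $h$-stable ideals of $\KK$ are $0$ and $\KK$, and $\KK$ is a domain.
\end{lem}

\begin{proof}
If an $h$-stable ideal contains $a\ne0$, then it contains the projection $\tau(aa^*)\one\ne0$ of $aa^*$ to $\ker h$.

Suppose that $ab=0$ with $a\ne0$. The ideal of all $x$ killed by a power of $b$ is $h$-stable, because $b^nx=0$ implies $b^{3n}h(x)=(\ad_{b^n}^3h)(x)=0$. Hence $b$ is nilpotent. Being a normal operator, it is zero.
\end{proof}

\section{Limit modules}

Let $M$ be a set with a $\KK$-module structure on $\C M$, such that objects act by nonnegative integer matrices and $V$ defines a connected graph. We call $M$ a \emph{limit module} if each ball $B_n(x)\subset M$ admits a bijection onto a ball $B_n(X)\subset\Irr$ which sends $x$ to $X$ and preserves the matrix entries of all summands of $V^{\otimes n}$.

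The set $\Irr$ is a limit module. Given points $x_k$ of a limit module, a subsequence of the balls $B_n(x_k)$ stabilizes for each $n$, since the valency is bounded. This defines a new limit module, which we call a \emph{limit} of $(M,x_k)$.

Operator inequalities between elements of $\KK$ pass from $\ell^2(\Irr)$ to $\ell^2(M)$. Also, $\KK$ acts faithfully on $\C M$: if $ax=0$ for some $x\in M$, then $aX=0$ for some $X\in\Irr$, so $a=0$ by Lemma \ref{domain}.

We say that an operator on $\C M$ has \emph{finite order} if it is killed by a power of $\ad_b$ for each $b\in\KK$. Such operators form an algebra. The next lemma is a standard fact about commutators (cf.\ \cite{Pu}).

\begin{lem}\label{KS}
A bounded operator $T$ of finite order commutes with $\KK$.
\end{lem}

\begin{proof}
For $b=b^*$, the function $s\mapsto e^{isb}Te^{-isb}$ on $\R$ is a bounded polynomial, and hence is constant.
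\end{proof}

We call $\ell\colon M\to\R$ \emph{linear} if it is Lipschitz for the graph metric and $[\ell,a]$ commutes with $\KK$ for all $a\in\KK$. Let $\LL(M)$ be the space of linear functions. Fix $x_0\in M$ and define $\deg x\in\LL(M)^*$ by $\ell\mapsto\ell(x)-\ell(x_0)$. This grades $\C M$. We write $a=\sum_\mu a[\mu]$ for the decomposition of $a\in\KK$ into homogeneous operators.

\begin{lem}\label{grading}
\textup{(1)} The operators $a[\mu]$ generate a commutative $*$-algebra $\KK'$ of bounded operators.

\textup{(2)} If $A$ is an object and $A[\mu]\ne0$, then $A[\mu]x\ne0$ for every $x\in M$.

\textup{(3)} The set $\Lambda_M=\deg M$ is a lattice of rank at most $\|V\|^2$. The linear functions are exactly the affine functions of $\deg$.
\end{lem}

\begin{proof}
For linear functions $\ell_i$, the operator $\ad_{\ell_1}\cdots\ad_{\ell_k}(a)$ is bounded and has finite order. So $\sum_\mu p(\mu)a[\mu]$ commutes with $b\in\KK$ for every polynomial $p$. Each matrix entry of the commutator involves only finitely many $\mu$. Hence $[a[\mu],b]=0$, and taking homogeneous components gives (1).

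If $A[\mu]x\ne0$ and $y$ is adjacent to $x$, then $VA[\mu]y=A[\mu]Vy\ne0$. This proves (2).

By (2), the set of $\mu$ with $V[\mu]\ne0$ is symmetric and has at most $\|V\|^2$ elements, and $\Lambda_M$ is the group it generates. Affine functions of $\deg$ are linear by (1).
\end{proof}

We call a product of nonzero operators $V[\mu]$ a \emph{monomial}. A monomial is a nonnegative matrix with no zero column. Every element of $\Lambda_M$ is the degree of a monomial, and any two vertices are joined by a nonzero entry of a monomial.

By (2), a linear function has the same set of increments at every vertex. So for each limit $M'$ of $(M,x_k)$ we get an injection $\LL(M)/\R\to\LL(M')/\R$. We call $M$ \emph{maximal} if $\Lambda_M$ has the largest possible rank. In this case the injection is bijective and $M'$ is again maximal.

\begin{prop}\label{quad}
Let $M$ be maximal and let $\epsilon\in\R$. Suppose that $g\colon M\to\R$ satisfies
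\begin{equation}\label{second}
 [[g,a],b]=\epsilon\,\Gamma(a,b)\qquad(a,b\in\KK).
\end{equation}
Then $g$ is a polynomial of degree at most two in $\deg$. If $\epsilon=0$, then $g$ is linear.
\end{prop}

\begin{proof}
Let $|g|_x$ be the maximum of $|g(y)-g(x)|$ over the neighbours $y$ of $x$. By \eqref{second},
\[
 [g,V^n]=nV^{n-1}[g,V]+\tbinom n2\epsilon\,\Gamma(V,V)V^{n-2}.
\]
The coefficients of $\Gamma(V,V)$ are dominated by those of a multiple of $V^2$. Comparing entries, we obtain a constant $C$ such that
\begin{equation}\label{growth}
 |g(z)-g(x)|\le n|g|_x+C|\epsilon|n^2\qquad(z\in B_n(x)).
\end{equation}
So the second assertion follows from the first. We put $N_g(x)=\min_{\ell\in\LL(M)}|g-\ell|_x$.

\emph{Step 1. The assertion holds if $N_g$ is bounded.}
Let $\ell_x\in\Hom(\Lambda_M,\R)$ attain the minimum at $x$. Applying \eqref{growth} to $g-\ell_x\circ\deg$, we get
\begin{equation}\label{local}
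 g(z)-g(x)=\ell_x(\deg z-\deg x)+O(n^2)\qquad(z\in B_n(x)),
\end{equation}
uniformly in $x$. By Lemma \ref{grading} (2), the case $n=2$ shows that $x\mapsto\ell_x$ is Lipschitz.

Fix $b=V[\mu]\ne0$ and put $P=[g,b]$. Its entries are
\begin{equation}\label{P}
 P_{yx}=b_{yx}\bigl(\ell_x(\mu)+O(1)\bigr)=b_{yx}\bigl(\ell_y(\mu)+O(1)\bigr).
\end{equation}
Let $u$ be a monomial of degree zero. Then $[g,u]$ is bounded by \eqref{local}. It is homogeneous and has finite order, so it commutes with $\KK'$ by Lemma \ref{KS}. The Jacobi identity gives $Pu=uP$. By \eqref{P}, we get $\ell_z(\mu)=\ell_x(\mu)+O(1)$ whenever $(bu)_{zx}\ne0$, with a bound independent of $u$. Therefore
\[
 \ell_x=\psi(\deg x)+O(1)
\]
for some map $\psi\colon\Lambda_M\to\Hom(\Lambda_M,\R)$.

Next let $u,u'$ be monomials of arbitrary degrees $\kappa,\kappa'$. The operator $[P,u]$ is bounded by \eqref{P} and the Lipschitz property, so it also commutes with $\KK'$. That is,
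\[
 Puu'+u'uP=uPu'+u'Pu .
\]
We evaluate this at an entry $(z,x_0)$ where $buu'$ is nonzero. This gives
\[
 \psi(\kappa+\kappa')+\psi(0)=\psi(\kappa)+\psi(\kappa')+O(1),
\]
uniformly in $\kappa,\kappa'$. Hence $\psi$ is within bounded distance of the additive map $\kappa\mapsto\lim_n2^{-n}\psi(2^n\kappa)$. So there is a bilinear form $B$ such that
\[
 g(y)-g(x)=2B(\deg x,\deg y-\deg x)+O(1)
\]
for adjacent $x,y$.

The identity $V[\mu]^nV[\nu]^n=V[\nu]^nV[\mu]^n$ gives two paths with the same endpoints. Summing along them, we get $n^2(B(\mu,\nu)-B(\nu,\mu))=O(n)$. So $B$ is symmetric, and $g_1=g-B(\deg,\deg)$ is Lipschitz. Since $g_1$ has finite order, Lemma \ref{KS} applied to $[g_1,a]$ shows that $g_1$ is linear.

\emph{Step 2. The function $N_g$ is bounded.}
Suppose not. For each $k$ there is $x_k$ such that $N_g(x_k)\ge k$ and $N_g\le2N_g(x_k)$ on $B_k(x_k)$. Otherwise $N_g$ would grow exponentially along a path, contrary to \eqref{growth}.

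Choose linear functions $\ell_k$ such that $g_k=(g-\ell_k)/N_g(x_k)$ satisfies $g_k(x_k)=0$ and $|g_k|_{x_k}=1$. By \eqref{growth}, a subsequence converges to a function $g'$ on a limit $(M',x')$ of $(M,x_k)$. This function satisfies \eqref{second} with $\epsilon=0$. Since $\LL(M')/\R=\LL(M)/\R$, we have $N_{g'}\le2$ and $N_{g'}(x')=1$. But Step 1 shows that $g'$ is linear, so $N_{g'}=0$. This is a contradiction.
\end{proof}

\begin{lem}\label{chi}
There is a $*$-character $\chi$ of the $C^*$-algebra generated by $\KK'$ with the following properties. If $b\in\KK'$ and $bx_0=0$, then $\chi(b)=0$. If $A$ is an object and $A[\mu]\ne0$, then $\chi(A[\mu])\ge1$.
\end{lem}

\begin{proof}
Formula \eqref{norm} also holds on $M$. So the support of the spectral measure of $x_0$ contains a character $\chi$ with $\chi(V)=\|V\|_{\ell^2(M)}$. It has the first property.

Choose unit vectors $u_n$ whose vector states converge to $\chi$. If $b\in\KK'$ has nonnegative entries, then $b\le CV^k$ entrywise for some $C$ and $k$. Hence
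\[
 0\le\langle b|u_n|,|u_n|\rangle-\operatorname{Re}\langle bu_n,u_n\rangle
 \le C\bigl(\langle V^k|u_n|,|u_n|\rangle-\langle V^ku_n,u_n\rangle\bigr)\longrightarrow0 .
\]
Thus $\operatorname{Re}\chi(b)\ge|\chi(b)|$, that is, $\chi(b)\ge0$. We apply this to $A[\mu]$ and to $A[\mu]^*A[\mu]-1$. The latter has nonnegative entries by Lemma \ref{grading} (2).
\end{proof}

\section{Characters and highest weights}

Fix a maximal limit module $M$, and bijections $\phi_n$ of the balls $B_n(x_0)$ onto balls in $\Irr$ as in the definition. Let $\Omega$ be a nonprincipal ultrapower of $\C$. Define $\tilde h\colon M\to\Omega$ by $\tilde h(x)=(h_{\phi_n(x)})_n$.

Let $\DD\subset\End(\KK)$ be the algebra generated by $\KK$ and $h$. Any relation in $\DD$ is checked on a basis vector inside a ball of fixed radius. Hence $\DD$ acts on $\Omega M$, with $h$ acting as $\tilde h$.

For each $\Q$-linear map $\varphi\colon\Omega\to\Q$, the function $\varphi\circ\tilde h$ satisfies \eqref{second} with $\epsilon=\varphi(1)$. By Proposition \ref{quad}, we have $\tilde h=Q(\deg)$, where
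\[
 Q(\mu)=(\mu,\mu)+(\text{an affine function }\Lambda_M\to\Omega)
\]
for a $\Q$-valued symmetric bilinear form $(\,,\,)$. Consequently,
\begin{equation}\label{GammaM}
 \Gamma(a,b)=2\sum_{\mu,\nu}(\mu,\nu)\,a[\mu]\,b[\nu]\qquad\text{on }\C M .
\end{equation}

Define a ring homomorphism $\ch_M\colon\KK\to\C[\Lambda_M]$ by $\ch_Ma=\sum_\mu\chi(a[\mu])e^\mu$. Let $\nabla$ be the vector-valued derivation with $\nabla e^\mu=\mu e^\mu$. By Lemma \ref{chi}, there is a surjection $\Omega\KK'x_0\to\Omega[\Lambda_M]$ sending $bx_0$ to $\chi(b)e^\mu$ for $b$ of degree $\mu$. It induces a representation $\pi_M$ of $\DD$ by differential operators, with
\[
 \pi_M(a)=\ch_Ma\quad(a\in\KK),\qquad\pi_M(h)=Q(\nabla).
\]

Let $\Lambda$ be the quotient of $\Lambda_M$ by the radical of the form, and let $r$ be its rank. Let $\ch\colon\KK\to\C[\Lambda]$ be induced by $\ch_M$. For an object $A$, the nonzero coefficients of $\ch A$ are real numbers $\ge1$, and $\ch A^*$ is obtained from $\ch A$ by $e^\mu\mapsto e^{-\mu}$. By \eqref{GammaM},
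\begin{equation}\label{chGamma}
 \ch\Gamma(a,b)=2(\nabla\ch a,\nabla\ch b).
\end{equation}

\begin{lem}\label{span}
The field $\C(\Lambda)$ is algebraic over $\ch\KK$, and the form on $\Lambda$ is positive definite.
\end{lem}

\begin{proof}
Since $h$ is a differential operator of order at most two on $\KK$, the operator $\ad_h^k(V)$ has order at most $k$. Hence $\ad_V^k\ad_h^k(V)$ lies in $\KK$. Applying $\pi_M$ and writing $\ch V=\sum m_\mu e^\mu$, we get
\[
 \sum_\mu m_\mu e^\mu\omega_\mu^k\in\ch\KK\quad(k\ge0),\qquad\text{where }\omega_\mu=(\mu,\nabla\ch V).
\]
The $\omega_\mu$ are distinct, because $\supp\ch V$ generates $\Lambda$ and the form is nondegenerate. Suppose that a $\C$-derivation $\partial$ of $\C(\Lambda)$ kills $\ch\KK$. Then
\[
 \sum_\mu m_\mu\bigl(\omega_\mu^k\,\partial e^\mu+k\,\omega_\mu^{k-1}e^\mu\,\partial\omega_\mu\bigr)=0\qquad(k\ge0).
\]
By the confluent Vandermonde determinant, $\partial e^\mu=0$ for $\mu\in\supp\ch V$. So $\partial=0$, which proves the first assertion.

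Let $t$ be a unitary character of $\Lambda$. The map $a\mapsto(\ch a)(t)$ is $\chi$ composed with conjugation by the unitary operator $t(\deg)$. For $b=b^*$, Lemma \ref{sign} and \eqref{chGamma} therefore give $(\nabla\ch b,\nabla\ch b)(t)\le0$. The vectors $(\nabla\ch b)(t)$ lie in $i\Lambda_\R$, and for generic $t$ they span this space by the first assertion. So the nondegenerate form is positive definite.
\end{proof}

\begin{prop}\label{flat}
The map $\ch$ is injective. Identifying $\KK$ with its image, we have
\[
 h=(\nabla+\xi,\nabla+\xi)+\mathrm{const},
\]
where $\xi$ is a rational vector field with real coefficients whose dual $1$-form is closed.
\end{prop}

\begin{proof}
Choose objects $A_1,\dots,A_r$ with algebraically independent characters. Put $\partial_i=\Gamma(A_i,\cdot)=[h,A_i]-h(A_i)\in\DD$ and $\delta=\det(\Gamma(A_i,A_j))$. By \eqref{chGamma}, $\ch\delta\ne0$. Let $(g^{ij})$ be the inverse of $(\Gamma(A_i,A_j))$ over $\KK[\delta^{-1}]$.

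By \eqref{GammaM} and faithfulness, all minors of $\Gamma$ of size $r+1$ vanish. Hence, for $a\in\KK$,
\begin{equation}\label{dep}
 \Gamma(a,\cdot)=\sum_ju_j\Gamma(A_j,\cdot),\qquad u_j=\sum_ig^{ij}\partial_i(a).
\end{equation}
Now any relation $\sum_kc_k\Gamma(a_k,\cdot)=0$ over $\KK$ implies
\[
 2\sum_kc_kh(a_k)+\sum_k\Gamma(c_k,a_k)=0 .
\]
Indeed, by \eqref{parts}, for every $b\in\KK$ we have
\[
 2\sum_k\tau(bc_kh(a_k))=-\sum_k\tau(\Gamma(bc_k,a_k))=-\sum_k\tau(b\,\Gamma(c_k,a_k)).
\]
We apply this to \eqref{dep} multiplied by $\delta$. The result is the operator identity
\begin{equation}\label{hform}
 h=\sum_{i,j}\bigl(\tfrac12\partial_j+h(A_j)\bigr)g^{ij}\partial_i .
\end{equation}
The prime ideal $\ker\ch$ does not contain $\delta$, and it is stable under the $\partial_i$ by \eqref{chGamma}. So it is $h$-stable, and it vanishes by Lemma \ref{domain}.

We now identify $\KK$ with its image. Then $\partial_i=2(\nabla A_i,\nabla)$, and \eqref{hform} has the form $h=(\nabla,\nabla)+2(\xi,\nabla)$ for a real rational vector field $\xi$.

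Multiplied on the left by $\delta^2$, \eqref{hform} is a relation in $\DD$. For $\mu$ in the radical of $\Lambda_M$, the operators $\pi_M(\partial_i)$ commute with $e^\mu$. Hence so does $Q(\nabla)$, and $Q$ descends to $\Lambda$. Completing the square by a translation of $\nabla$, we obtain a representation $\pi$ of $\DD$ on $\Omega[\Lambda]$ such that
\[
 \pi(a)=a\quad(a\in\KK),\qquad\pi(h)=(\nabla,\nabla)+\mathrm{const}.
\]
It follows that $\pi(\partial_i)=2(\nabla A_i,\nabla-\xi)$.

The derivation $[\partial_i,\partial_j]$ is a combination of the $\partial_k$ over $\KK[\delta^{-1}]$. Applying $\pi$ to this relation shows that the connection $\nabla-\xi$ is flat. So $\xi$ is closed, and $\nabla\mapsto\nabla-\xi$ defines an automorphism $\sigma$ of the algebra of rational differential operators which fixes the functions. It agrees with $\pi$ on $\KK$ and on the $\partial_i$. By \eqref{hform}, it also agrees with $\pi$ on $h$. Thus $h=\sigma^{-1}\pi(h)$, as required.
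\end{proof}

Fix an order on $\Lambda$. We call the largest element of $\supp\ch X$ the \emph{highest weight} of $X\in\Irr$, and we denote the set of highest weights by $\Lambda_+$.

\begin{thm}\label{hw}
\textup{(1)} For each $\lambda\in\Lambda_+$, exactly one simple object $X_\lambda$ has highest weight $\lambda$. There is $\rho\in\Lambda_\R$ such that $h_{X_\lambda}=(\lambda,\lambda+2\rho)$.

\textup{(2)} The set $\Lambda_+$ is a monoid. The object $X_\lambda\otimes X_\mu$ is the direct sum of one copy of $X_{\lambda+\mu}$ and objects $X_\nu$ with $\nu<\lambda+\mu$.

\textup{(3)} For each object $A$ there is $\lambda_A\in\Lambda_+$ such that, for $\lambda\in\lambda_A+\Lambda_+$, every simple summand of $X_\lambda\otimes A$ has the form $X_{\lambda+\mu}$ with $\mu\in\supp\ch A$.
\end{thm}

\begin{proof}
Expand $\xi$ as a series in decreasing exponents. Since $\xi$ is closed,
\[
 \xi=\rho+\sum_{\gamma\ne0}s_\gamma\,\gamma\,e^\gamma\qquad(\rho\in\Lambda_\R,\ s_\gamma\in\R).
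\]
Since $h(1)=0$, the function $(\nabla,\xi)+(\xi,\xi)$ is constant. A leading exponent $\gamma>0$ would give it the nonzero term $s_\gamma^2(\gamma,\gamma)e^{2\gamma}$. So only $\gamma<0$ occur.

Put $D=\exp\sum s_\gamma e^\gamma$. Then Proposition \ref{flat} gives $DhD^{-1}=(\nabla,\nabla+2\rho)$. Hence, for $X\in\Irr$, the series $\hat X=D\ch X$ is supported on the sphere
\begin{equation}\label{sphere}
 (\mu+\rho,\mu+\rho)=h_X+(\rho,\rho).
\end{equation}
In particular, $D=\hat\one$ and all $\hat X$ lie in $\R[\Lambda]$.

Give $\R[\Lambda]$ the inner product for which the $e^\mu$ are orthonormal. By \eqref{sphere}, $\langle\hat X,D\rangle=0$ for $X\ne\one$. Therefore
\begin{equation}\label{orth}
 \langle\hat X,\hat Y\rangle=\langle D\ch(XY^*),D\rangle=\delta_{XY}\langle D,D\rangle .
\end{equation}

Let $\mu\in\supp\hat X$. By \eqref{sphere}, $\mu$ is the only point of $\supp\hat X$ which maximizes $(\mu+\rho,\cdot)$. The Newton polytope of a product is the sum of the Newton polytopes of the factors. So this functional has a unique maximizer $\gamma(\mu)$ on $\supp D$, and the coefficients satisfy
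\begin{equation}\label{vertex}
 \hat X_\mu=D_{\gamma(\mu)}\,(\ch X)_{\mu-\gamma(\mu)},\qquad(\ch X)_{\mu-\gamma(\mu)}\ge1 .
\end{equation}
Note that $\gamma(\mu)$ does not depend on $X$. Every point of $\supp D$ is a vertex of its Newton polytope, and so is a summand of a vertex of the Newton polytope of $\hat X$. Thus $\gamma\colon\supp\hat X\to\supp D$ is surjective.

By \eqref{vertex}, every common support point contributes positively to $\langle\hat X,\hat Y\rangle$. So \eqref{orth} shows that the sets $\supp\hat X$ are pairwise disjoint. This proves (1). For $X=Y$, \eqref{orth} and \eqref{vertex} show that $\gamma$ is bijective on $\supp\hat X$ and that $(\ch X)_{\mu-\gamma(\mu)}=1$. In particular, $\ch X$ has leading coefficient $1$. This proves (2).

Consider the open cone
\[
 \mathfrak c=\{x\in\Lambda_\R\mid(x,\gamma)<0\text{ for all }\gamma\in\supp D\setminus\{0\}\}.
\]
The highest weight of $X$ is the unique $\mu\in\supp\hat X$ with $\gamma(\mu)=0$, that is, with $\mu+\rho\in\mathfrak c$. Applying this to the multiples of $\lambda\in\Lambda_+$ gives $\Lambda_+\subset\bar{\mathfrak c}$. By (1), $\Lambda_+$ contains the leading exponent of every nonzero element of $\KK$. So it spans $\Lambda_\R$ by Lemma \ref{span}, and hence it contains a point of $\mathfrak c$.

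Let $\lambda_A$ be a multiple of this point such that $\lambda_A+\rho+\supp\ch A\subset\mathfrak c$. Let $\lambda\in\lambda_A+\Lambda_+$ and let $Z$ be a simple summand of $X_\lambda\otimes A$. Then $X_\lambda$ occurs in $Z\otimes A^*$. By disjointness of supports, $e^\lambda$ occurs in $\hat Z\ch A^*$. So $\lambda+\mu\in\supp\hat Z$ for some $\mu\in\supp\ch A$. Since $\lambda+\mu+\rho\in\mathfrak c$, this is the highest weight of $Z$. This proves (3).
\end{proof}

\section{A classification of ribbon categories with positive twist}

From now on, we replace $\Lambda$ by the subgroup generated by $\Lambda_+$. For an embedding $\iota_{\lambda,\mu}\colon X_{\lambda+\mu}\to X_\lambda\otimes X_\mu$, we denote its unique left inverse by $p_{\lambda,\mu}$.

\begin{lem}\label{cartan}
The $\iota_{\lambda,\mu}$ can be chosen to be coassociative, with $\iota_{0,\lambda}=\iota_{\lambda,0}=1$. Then the $p_{\lambda,\mu}$ are associative, and
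\[
 c_{X_\lambda,X_\mu}\iota_{\lambda,\mu}=f(\lambda,\mu)\,\iota_{\mu,\lambda}
\]
for a bicharacter $f$ on $\Lambda$ such that $v(f(\lambda,\mu)f(\mu,\lambda))=2(\lambda,\mu)$.
\end{lem}

\begin{proof}
For an arbitrary normalized choice, the failure of coassociativity is a normalized $3$-cocycle $\omega$ on $\Lambda_+$. A cancellative commutative monoid has the same cohomology as its group of fractions \cite[Ch.~X, \S4]{CE}. So the class of $\omega$ is determined by its antisymmetrization, which lies in $\Hom(\bigwedge^3\Lambda,\C^\times)=H^3(\Lambda,\C^\times)$.

By the hexagon axiom, the ratio $\omega(\lambda,\mu,\nu)\omega(\mu,\nu,\lambda)/\omega(\mu,\lambda,\nu)$ is symmetric in $\mu$ and $\nu$. This says that the antisymmetrization is trivial. So we can rescale the embeddings to get $\omega=1$. The hexagon axioms then say that $f$ is a bicharacter. The last formula follows from Theorem \ref{hw} (1).
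\end{proof}

\begin{prop}\label{fiber}
There is a tensor functor $\FF$ from $\CC$ to finite-dimensional $\Lambda$-graded spaces such that $\lambda$ is the largest weight of $\FF(X_\lambda)$. It sends the braiding to the flip composed with $\mathsf f\,\Theta$, where $\Theta=1+\sum_{\beta>0}\Theta_\beta$ and $\Theta_\beta$ has bidegree $(\beta,-\beta)$.
\end{prop}

\begin{proof}
For $\lambda,\lambda+\mu\in\Lambda_+$, put $H_\lambda^\mu(A)=\Hom(X_{\lambda+\mu},X_\lambda\otimes A)$. For $\Phi\in H^\mu_\lambda(A)$ and $\Psi\in H^\nu_\eta(B)$, define $\Phi\cdot\Psi\in H^{\mu+\nu}_{\lambda+\eta}(A\otimes B)$ by
\[
 \Phi\cdot\Psi=f(\mu,\eta)^{-1}(p_{\lambda,\eta}\otimes1\otimes1)(1\otimes c_{A,X_\eta}\otimes1)(\Phi\otimes\Psi)\,\iota_{\lambda+\mu,\eta+\nu}.
\]
This product is associative, by Lemma \ref{cartan} and the naturality of $c$. Let $1_\eta\in H^0_\eta(\one)$ be the identity of $X_\eta$. Then $1_\eta\cdot1_\kappa=1_{\eta+\kappa}$. Moreover, the equality $c_{X_\lambda\otimes A,X_\eta}(\Phi\otimes1)=(1\otimes\Phi)c_{X_{\lambda+\mu},X_\eta}$ gives $\Phi\cdot1_\eta=1_\eta\cdot\Phi$. We set
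\[
 \FF(A)=\bigoplus_{\mu\in\Lambda}\ \varinjlim_\lambda H^\mu_\lambda(A),
\]
with transition maps $\Phi\mapsto1_\eta\cdot\Phi$.

This space is finite-dimensional, by Theorem \ref{hw} (3) and the bound $\dim H^\mu_\lambda(A)\le\|A\|$. Since $1_\eta\cdot\iota_{\lambda,\mu}=\iota_{\eta+\lambda,\mu}$, the largest weight of $\FF(X_\mu)$ is $\mu$. Also $\FF(\one)=\C$. The product induces natural, associative and unital maps $\FF(A)\otimes\FF(B)\to\FF(A\otimes B)$. We show that they are bijective.

When $\eta=\lambda+\mu$, put $\Phi\star\Psi=(\Phi\otimes1)\Psi$. By semisimplicity,
\[
 H^\gamma_\lambda(A\otimes B)\cong\bigoplus_\mu H^\mu_\lambda(A)\otimes H^{\gamma-\mu}_{\lambda+\mu}(B)
\]
via $\star$. For $\lambda\in\lambda_A+\Lambda_+$, the index $\mu$ runs over a fixed finite set. We write $\equiv_\mu$ for congruence modulo the summands with index less than $\mu$. Then
\begin{align}
 1_\kappa\cdot(\Phi\star\Psi)&\equiv_\mu(1_\kappa\cdot\Phi)\star(1_\kappa\cdot\Psi)\qquad(\eta=\lambda+\mu),\label{t1}\\
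 \Phi\cdot\Psi&\equiv_\mu(\Phi\cdot1_\eta)\star(1_{\lambda+\mu}\cdot\Psi),\label{t2}\\
 (1\otimes c_{A,B})(\Phi\cdot\Psi)&\equiv_\nu f(\mu,\nu)\,(1_\lambda\cdot\Psi)\star(\Phi\cdot1_{\eta+\nu}).\label{t3}
\end{align}
Indeed, the left-hand sides factor through $X_\kappa\otimes X_{\lambda+\mu}\otimes B$, $X_{\lambda+\mu}\otimes X_\eta\otimes B$ and $X_\lambda\otimes X_{\eta+\nu}\otimes A$ respectively. We insert $1=\iota p+(1-\iota p)$ on the first two factors. The first term gives the right-hand side, and the second term has smaller index by Theorem \ref{hw} (2).

By \eqref{t1} and the exactness of direct limits, $\FF(A\otimes B)$ has a finite filtration with associated graded space $\FF(A)\otimes\FF(B)$. By \eqref{t2}, the product induces the identity on this space, so it is bijective. Finally, \eqref{t3} is the assertion about the braiding.
\end{proof}

\begin{thm}\label{main}
Let $\CC$ be a finitely generated semisimple ribbon category over $\C$ of moderate growth. Suppose that a homomorphism $v\colon\C^\times\to\Q$ satisfies $v(\theta_X)>0$ for every simple object $X\not\cong\one$. Then there is an equivalence of braided tensor categories
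\[
 \CC\simeq\CC(G,f),
\]
where $G$ is a connected reductive group and $f$ is an admissible bicharacter on its weight lattice such that $\mu\mapsto v(f(\mu,\mu))$ is positive definite.
\end{thm}

\begin{proof}
Let $\FF$ and $\Theta$ be as in Proposition \ref{fiber}, with $\Theta_0=1$ and $\Theta_\beta=0$ for $\beta<0$. For a natural endomorphism $x$ of $\FF$, let $\Delta(x)$ denote its action on $\FF(A)\otimes\FF(B)=\FF(A\otimes B)$. The hexagon axioms read
\begin{equation}\label{hex}
\begin{aligned}
 (\Delta\otimes1)\Theta_\beta&=\sum_{\beta'+\beta''=\beta}(\Theta_{\beta'})_{13}(K_{\beta'})_2(\Theta_{\beta''})_{23},\\
 (1\otimes\Delta)\Theta_\beta&=\sum_{\beta'+\beta''=\beta}(\Theta_{\beta'})_{13}(L_{\beta'})_2(\Theta_{\beta''})_{12}.
\end{aligned}
\end{equation}
Let $E,F$ be natural endomorphisms of degrees $\alpha,-\alpha$ with coproducts as in \eqref{cop}. Since $\Delta(E)$ and $\Delta(F)$ commute with the braiding, we have
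\begin{equation}\label{int}
\begin{aligned}
 {}[\Theta_\beta,F\otimes1]&=(K_\alpha\otimes F)\Theta_{\beta-\alpha}-\Theta_{\beta-\alpha}(L_\alpha\otimes F),\\
 [1\otimes E,\Theta_\beta]&=\Theta_{\beta-\alpha}(E\otimes K_\alpha)-(E\otimes L_\alpha)\Theta_{\beta-\alpha}.
\end{aligned}
\end{equation}

Consider families $(E_i,F_i)_{i\in I}$ of natural endomorphisms of degrees $\pm\alpha_i$, with $\alpha_i>0$, which satisfy \eqref{EF} and \eqref{cop}. The empty family is one. Lemma \ref{roots} applies to $W=\FF(V)$, so there is a family with $\#I$ maximal. It determines a group $G$, and it lifts $\FF$ to a tensor functor $\CC\to\CC(G,f)$. Let $\Theta'$ be the operator of Proposition \ref{std} for $\CC(G,f)$. It satisfies \eqref{hex}, and it satisfies \eqref{int} for the $E_i$ and $F_i$.

We claim that $\Theta=\Theta'$. If not, then by \eqref{hex} they differ on $\FF(V)\otimes\FF(V)$. Let $\beta$ be the least degree in which they differ there. By \eqref{hex}, they agree on all objects in degrees less than $\beta$. So $Y=\Theta_\beta-\Theta'_\beta$ satisfies
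\[
 (\Delta\otimes1)Y=Y_{13}(K_\beta)_2+Y_{23},\qquad(1\otimes\Delta)Y=Y_{12}+(L_\beta)_2Y_{13}.
\]
Thus the two legs of $Y$ have coproducts as in \eqref{cop}. Such endomorphisms are determined by their values on $\FF(V)$. Hence $Y=\sum_kE'_k\otimes F'_k$ is a finite nonempty sum, where the $E'_k$ are linearly independent and so are the $F'_k$.

Subtracting the equations \eqref{int} for $\Theta$ and $\Theta'$, we get $[Y,F_i\otimes1]=[1\otimes E_i,Y]=0$. Therefore $[E'_k,F_i]=[E_i,F'_k]=0$ for $i\in I$. In particular, $F'_l\otimes1$ commutes with $\Theta'_\beta$. Now \eqref{int} for $F=F'_l$ gives
\[
 \sum_k[E'_k,F'_l]\otimes F'_k=(K_\beta-L_\beta)\otimes F'_l .
\]
So $[E'_k,F'_l]=\delta_{kl}(K_\beta-L_\beta)$, and the pairs $(E'_k,F'_k)$ enlarge our family. This contradiction proves the claim. Hence $\FF\colon\CC\to\CC(G,f)$ is braided.

Let $X$ be a simple object such that $\FF(X)$ has a nonzero invariant vector. Let $\phi\colon X\to X\otimes A\otimes A^*$ be the morphism which corresponds to $c_{A,X}c_{X,A}-1$ by duality. Then $\FF(\phi)$ kills that vector. So $\phi$ is not a split monomorphism, and it vanishes because $X$ is simple. Taking $A=X^*$, we get $\theta_X^2=1$, and hence $X\cong\one$. It follows that $\Hom(\one,A)\to\Hom(\one,\FF(A))$ is bijective for all $A$. By rigidity, $\FF$ is fully faithful.

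In particular, $\FF(X_\lambda)=L(\lambda)$. For a dominant weight $\mu$, choose $\lambda\in\Lambda_+$ with $\lambda+\mu\in\Lambda_+$. Then $L(\mu)$ is a summand of $\FF(X_\lambda^*\otimes X_{\lambda+\mu})$. So $\FF$ is an equivalence.
\end{proof}

\begin{cor}\label{simple}
Let $\CC$ be a semisimple ribbon category of moderate growth with no proper nontrivial tensor subcategory. Suppose that, for some $v$, the function $v(\theta_X)$ is bounded below and not identically zero. Then $\CC\simeq\CC(G,f)$ for a simple group $G$ of adjoint type.
\end{cor}

\begin{proof}
Any nontrivial simple object generates $\CC$ together with its dual. By Lemma \ref{sign}, $\CC$ has positive twist. In Theorem \ref{main}, each quotient of $G$ gives a tensor subcategory, so $G$ is simple and adjoint.
\end{proof}

\noindent{\it Remark.}
(1) The converse of Theorem \ref{main} also holds. If $v(f(\mu,\mu))$ is positive definite, then $v(\theta_{L(\lambda)})=(\lambda,\lambda+2\rho)$, where $\rho$ is half the sum of the positive roots. This is positive for $\lambda\ne0$.

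(2) The ribbon structures on $\CC(G,f)$ differ by homomorphisms $\Lambda\to\{\pm1\}$ which are trivial on the roots. So Theorem \ref{main} also determines the twist of $\CC$ up to such signs.

\section{Lattice models}

Let $(\mathcal G,w)$ be a closable star-triangular face model over $\C$ in the sense of \cite{Ha}. Vertex models are the case where the graph $\mathcal G$ has one vertex. By \cite[Theorem 6.5]{Ha}, the Hopf closure $\mathrm{Hc}(\mathfrak A(w))$ has a ribbon functional. We fix one, so that its finite-dimensional comodules form a ribbon category. We assume that $\End(\one)=\C$, which is automatic for vertex models.

Let $U=\C\mathcal G^1$, and let $I_w$ be the invariant of framed links obtained by colouring every component with $U$. Let $\mathcal S_w$ be the class of indecomposable summands of tensor products of copies of $U$ and $U^*$ which have nonzero quantum dimension. The twist has a single eigenvalue $\theta_X$ on each $X\in\mathcal S_w$. We do not assume that the comodules are semisimple.

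\begin{thm}\label{lattice}
Suppose that a homomorphism $v\colon\C^\times\to\Q$ satisfies $v(\theta_X)>0$ for all $X\in\mathcal S_w$ with $X\not\cong\one$. Then there are a connected reductive group $G$, an admissible bicharacter $f$ and a ribbon structure on $\CC(G,f)$ such that $I_w$ is the Reshetikhin--Turaev invariant of an object of $\CC(G,f)$. If $\mathrm{Hc}(\mathfrak A(w))$ is cosemisimple, then its category of finite-dimensional comodules is braided equivalent to $\CC(G,f)$.
\end{thm}

\begin{proof}
Let $\CC_w$ be the category of summands of direct sums of tensor powers of $U\oplus U^*$. It is a full subcategory of an abelian ribbon category, so nilpotent endomorphisms have trace zero. Hence its quotient $\bar\CC_w$ by the negligible morphisms is a semisimple ribbon category whose simple objects are the members of $\mathcal S_w$ (see \cite{EO}). The quotient functor preserves link invariants.

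The length of $(U\oplus U^*)^{\otimes n}$ in $\bar\CC_w$ is at most $(2\dim U)^n$ for $n\ge1$. So Theorem \ref{main} applies to $\bar\CC_w$, and $I_w$ is the invariant of the image of $U$. In the cosemisimple case, $\bar\CC_w=\CC_w$ is the whole category of finite-dimensional comodules.
\end{proof}

\noindent{\it Remark.}
A semisimple face model which satisfies this hypothesis has the same link invariants as a vertex model. This is because Proposition \ref{fiber} provides a fiber functor, although none was given at the outset.

\begin{thebibliography}{PHR}
\bibitem[ARS]{ARS} N. Andruskiewitsch, D. Radford and H.-J. Schneider, Complete reducibility theorems for modules over pointed Hopf algebras, J. Algebra 324 (2010).
\bibitem[AS]{AS} N. Andruskiewitsch and H.-J. Schneider, A characterization of quantum groups, J. Reine Angew. Math. 577 (2004).
\bibitem[CE]{CE} H. Cartan and S. Eilenberg, Homological Algebra, Princeton Univ. Press, 1956.
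\bibitem[De]{De} P. Deligne, Cat\'egories tensorielles, Mosc. Math. J. 2 (2002).
\bibitem[Dr]{Dr} V. G. Drinfeld, Quasi-Hopf algebras, Leningrad Math. J. 1 (1990).
\bibitem[Et]{Et} P. Etingof, On Vafa's theorem for tensor categories, Math. Res. Lett. 9 (2002).
\bibitem[EO]{EO} P. Etingof and V. Ostrik, On semisimplification of tensor categories, in Representation Theory and Algebraic Geometry, Birkh\"auser, 2022.
\bibitem[Fr]{Fr} H. Freudenthal, Zur Berechnung der Charaktere der halbeinfachen Lieschen Gruppen I, Indag. Math. 16 (1954).
\bibitem[Ha]{Ha} T. Hayashi, Coribbon Hopf (face) algebras generated by lattice models, J. Algebra 233 (2000).
\bibitem[Ja]{Ja} J. C. Jantzen, Lectures on Quantum Groups, Amer. Math. Soc., 1996.
\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Tensor structures arising from affine Lie algebras III, J. Amer. Math. Soc. 7 (1994).
\bibitem[KW]{KW} D. Kazhdan and H. Wenzl, Reconstructing monoidal categories, Adv. Soviet Math. 16 (1993).
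\bibitem[Lu]{Lu} G. Lusztig, Introduction to Quantum Groups, Birkh\"auser, 1993.
\bibitem[MW]{MW} L. Martirosyan and H. Wenzl, Reconstruction of tensor categories of type $G_2$, arXiv:2510.09922.
\bibitem[NT]{NT} S. Neshveyev and L. Tuset, Notes on the Kazhdan--Lusztig theorem on equivalence of the Drinfeld category and the category of $U_q\mathfrak g$-modules, Algebr. Represent. Theory 14 (2011).
\bibitem[PHR]{PHR} Y. Pei, N. Hu and M. Rosso, Multi-parameter quantum groups and quantum shuffles I, Contemp. Math. 506 (2010).
\bibitem[Pu]{Pu} C. R. Putnam, Commutation Properties of Hilbert Space Operators and Related Topics, Springer, 1967.
\bibitem[RTF]{RTF} N. Reshetikhin, L. Takhtajan and L. Faddeev, Quantization of Lie groups and Lie algebras, Leningrad Math. J. 1 (1990).
\bibitem[Ro]{Ro} M. Rosso, Quantum groups and quantum shuffles, Invent. Math. 133 (1998).
\bibitem[TW]{TW} I. Tuba and H. Wenzl, On braided tensor categories of type $BCD$, J. Reine Angew. Math. 581 (2005).
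\bibitem[Va]{Va} C. Vafa, Toward classification of conformal theories, Phys. Lett. B 206 (1988).
\end{thebibliography}

\end{document}
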